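\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremx}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\hk}{\widehat{k}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Nash}{Nash}
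\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title{Nash blowups in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a normalized Nash blowup for normal schemes over $\ZZ$ with smooth generic fiber. In every dimension, we show that it is an isomorphism exactly when the scheme is regular. We then prove that its iteration resolves the singularities of every arithmetic surface. This extends to mixed characteristic the theorems of A.~Nobile, H.~Hironaka and M.~Spivakovsky.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

J.~G.~Semple \cite{Sem} and J.~Nash proposed to resolve singularities by repeatedly passing to the graph of the Gauss map. The proposal is attractive because it requires no choices and no invariants. Its principal success is in dimension two. Following work of G.~Gonz\'alez-Sprinberg \cite{GS} and H.~Hironaka \cite{Hir}, M.~Spivakovsky \cite{Spi} proved that normalized Nash blowups resolve every complex surface. The corresponding statement is false in dimension four and higher \cite{CDLL}.

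The theory rests on Nobile's Theorem \cite{Nob}: a singular complex variety is always changed by its Nash blowup. D.~Duarte and L.~N\'u\~nez-Betancourt \cite{DNB} proved this for normal varieties in prime characteristic, and so reopened the resolution question outside characteristic zero. With J.~Jeffries, they answered it for toric surfaces \cite{DJNB}.

All these results need a ground field. For a scheme over $\ZZ$, the Gauss map of the relative tangent spaces is the wrong object. It modifies the regular surface $\Spec\ZZ[x,y]/(xy-p)$, and no sequence of blowups makes this surface smooth over $\ZZ$. What is missing is a derivative in the direction of $p$. In our first result we construct a Nash blowup that takes this direction into account. Arithmetic varieties are defined at the end of this introduction.

\begin{theoremx}[{see Theorem \ref{ThmExist} and Corollary \ref{CorUniv}}]\label{A}
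Let $X$ be an arithmetic variety. There is a canonical projective birational morphism $\Nash(X)\to X$, with $\Nash(X)$ normal, that has the following property. A birational morphism $Y\to X$ from a regular arithmetic variety factors through $\Nash(X)$ if and only if $\Fitt_0(\Omega_{Y/X})$ is invertible.
\end{theoremx}

Over a perfect field, this is the usual property of the normalized Nash blowup. We next obtain Nobile's Theorem in a strong form.

\begin{theoremx}[{see Theorem \ref{ThmNobile}}]\label{B}
Let $X$ be an arithmetic variety. The preimage of $\Sing(X)$ in $\Nash(X)$ has pure codimension one. In particular, $\Nash(X)\to X$ is an isomorphism if and only if $X$ is regular.
\end{theoremx}

For isolated complex singularities, the first assertion is due to A.~Hennings \cite{Hen}. Our main result is Spivakovsky's Theorem in mixed characteristic. There is no restriction on the singularities or on the primes involved.

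\begin{theoremx}[{see Theorem \ref{ThmMain}}]\label{C}
Let $X$ be an arithmetic surface. Set $X_0=X$ and $X_{n+1}=\Nash(X_n)$. Then, $X_n$ is regular for $n\gg0$.
\end{theoremx}

The proof uses the existence of a resolution \cite{Lip78}, so it does not give a new proof of that fact. It also gives no bound for $n$.

We close with a description of the methods. Differentials in the direction of $p$ were studied by T.~Saito \cite{Sai} and by M.~Hochster and J.~Jeffries \cite{HJ}, but their modules are killed by $p$. For Theorem \ref{A} we use instead an explicit form of the Faltings extension \cite{Fal}, which lives on the absolute integral closure, and we descend its determinant by a norm. This follows the principle that regular rings should be smooth over an absolute base \cite{BL}. In Theorem \ref{B}, a result of L.~Ma and P.~H.~Quy \cite{MQ} plays the role that Kunz's Theorem plays in \cite{DNB}. The plan for Theorem \ref{C} is that of Hironaka and Spivakovsky: we reach sandwiched singularities, then minimal ones, and then regular points. The new difficulty is that the Jacobian of two independent monomials can vanish modulo $p$. We control the terms that replace it in Section \ref{SecSand}.

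\medskip
\noindent\textbf{Convention:} Throughout this paper, $\Lambda$ is either $\ZZ$ or the ring of Witt vectors of a perfect field of prime characteristic. An \emph{arithmetic variety} $X$ is a normal, integral, separated scheme, flat and of finite type over $\Lambda$, with smooth generic fiber. We write $K$ for its function field and $d-1$ for its relative dimension. If $d=2$, we call $X$ an \emph{arithmetic surface}; in this case the condition on the generic fiber is automatic. Nash blowups are always normalized.

\section{Nash blowups and Mather discrepancies}

In this section we define $\Nash(X)$. We start from the Mather discrepancy \cite{dFEI}, which makes sense without a ground field.

A \emph{divisor over} $X$ is a prime divisor $E$ on a normal scheme that is birational and of finite type over $X$. We write $\cO_E$ and $v_E$ for its local ring and its valuation. The dualizing module $\omega_E$ of $\cO_E$ over $\Lambda$ is a lattice in $\omega_K=\Omega^{d-1}_{K/\Lambda}$. It defines a function $\ord_E$ on each $\omega_K^{\otimes N}$.

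\begin{definition}
The \emph{Mather discrepancy} $\hk_E(X)$ is the length of $\Omega_{\cO_E/\cO_X}$.
\end{definition}

\begin{lemma}\label{LemMather}
Let $Y\to X$ be birational of finite type, and let $E$ be a divisor over $Y$.
\begin{enumerate}
\item We have $\hk_E(Y)\le\hk_E(X)$.
\item If $Y$ is regular and $\eta$ generates $\omega_Y$ at the center of $E$, then
$\hk_E(X)=v_E(\Fitt_0\Omega_{Y/X})+\ord_E(\eta)$.
\item If the center of $E$ is a closed point $x\in X$ of prime characteristic, then $\hk_E(X)+1\ge d\,v_E(\m_x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim is clear. In (2), the cotangent complex of $\cO_E$ over $\cO_Y$ is an injective map of free modules of equal rank, and its determinant has value $\ord_E(\eta)$. Hence the sequence $0\to\Omega_{Y/X}\otimes\cO_E\to\Omega_{\cO_E/\cO_X}\to\Omega_{\cO_E/\cO_Y}\to0$ is exact, and we add lengths. In (3), let $a=v_E(\m_x)$. The field $k(x)$ is perfect, and $\cO_E/\m_x\cO_E\cong k(E)[t]/(t^a)$, where $k(E)$ has transcendence degree $d-1$. The module of differentials of this $k(x)$-algebra has length at least $da-1$, and it is a quotient of $\Omega_{\cO_E/\cO_X}$.
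\end{proof}

Over a perfect field, the image of $\Omega^d_X$ in $\Omega^d_K$ has order $\hk_E(X)$ along every $E$, and its blowup is the Nash blowup. The next theorem provides a substitute for this sheaf.

\begin{theorem}\label{ThmExist}
Let $X$ be an arithmetic variety. There exist $N\ge1$ and a coherent $\cO_X$-module $\cN\subseteq\omega_K^{\otimes N}$ such that $\ord_E(\cN)=N\hk_E(X)$ for every divisor $E$ over $X$.
\end{theorem}

\begin{proof}
Divisorial valuations determine integral closures. So local solutions glue, after taking suitable powers and then integral closures. Thus we may assume that $X=\Spec R$, where $R=T/I$, $T=\Lambda[x_1,\dots,x_n]$, and $R[1/p]$ is smooth over $\Lambda$ for some prime $p$.

Let $R^+$ be the integral closure of $R$ in $\overline K$. Its $p$-adic completion $B$ is perfectoid and $p$-torsion free. The kernel of Fontaine's map $A_{\inf}(B)\to B$ is generated by the nonzerodivisor $\xi=p-[p^\flat]$ \cite[Section 3]{BMS}. We lift $T\to B$ to a $\Lambda$-algebra map $T\to A_{\inf}(B)/\xi^2$. It sends $f\in I$ to $\kappa(f)\xi$, where $\kappa:I/I^2\to B$ is linear.

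We can arrange that $\kappa$ takes values in $R^+$. Indeed, $I/I^2\to\Omega_T\otimes R$ is split injective after inverting $p$. Then, $p^m\kappa(f)=\sum a_i\,\partial f/\partial x_i$ for some $m$ and some $a_i\in B$. A change of the lifts of the $x_i$ changes the $a_i$ by arbitrary elements of $p^mB$. Since $B/p^m=R^+/p^m$, we may take $a_i\in R^+$, and the claim follows. We set
\[
M=\coker\big(I\otimes R^+\xrightarrow{(d,\kappa)}(\Omega_T\otimes R^+)\oplus R^+\big).
\]
The space $M\otimes\overline K$ is an extension of $\Omega_{K/\Lambda}\otimes\overline K$ by $\overline K$. Thus its determinant is $\omega_K\otimes\overline K$. Let $\cN^+\subseteq\omega_K\otimes\overline K$ be the image of $\bigwedge^dM$.

We claim that $\cN^+$ has order $\hk_E(X)$ for every extension of $v_E$ to $\overline K$. If $v_E(p)=0$, this follows from Lemma \ref{LemMather}(2), because $\cN^+[1/p]=\omega_R\otimes R^+[1/p]$. Suppose that $v_E(p)>0$. Let $V$ be the completed valuation ring of the extension, and let $\KK$ be its residue field. We write $\cO_E=T'/I'$, where $(T',\m')$ is a localization of a polynomial ring over $T$. We extend $T\to A_{\inf}(V)/\xi^2$ to $T'$, and we define a $V$-module $M'$ from $(T',I')$ as above.

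The map $(d,\kappa):I'/I'^2\otimes V\to(\Omega_{T'}\otimes V)\oplus V$ is split injective. To see this, we reduce it to $\KK$. This replaces $A_{\inf}(V)/\xi^2$ by $W_2(\KK)$ and $\xi$ by $p$. The reduction factors as
\[
I'\otimes\KK\longrightarrow\m'/\m'^2\otimes\KK\longrightarrow(\Omega_{T'}\otimes\KK)\oplus\KK .
\]
The first map is injective because $\cO_E$ is regular. The second one sends $p$ to $(0,1)$, and $d$ is injective on $\m'/(\m'^2,p)$ because $k(E)$ is separable over $\Lambda/p$. Hence $M'$ is free of rank $d$, with determinant $\omega_E\otimes V$. The cokernel of $M\otimes V\to M'$ is $\Omega_{\cO_E/R}\otimes V$. Taking determinants proves the claim.

Finally, we write $\cN^+=(c_1,\dots,c_r)\eta$, with $\eta\in\omega_K$ and with the $c_i$ in a Galois extension of $K$ of degree $N$. Let $\fa\subseteq K$ be the $R$-module generated by the coefficients of the polynomial $\prod_\sigma\sum_i\sigma(c_i)y_i$. By Gauss's Lemma, $\cN=\fa\eta^N$ has the required orders.
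\end{proof}

\begin{definition}
The \emph{Nash blowup} $\pi:\Nash(X)\to X$ is the normalized blowup of $\cN$. It does not depend on the choice of $(N,\cN)$.
\end{definition}

\begin{corollary}\label{CorUniv}
Let $Y\to X$ be a birational morphism of arithmetic varieties, with $Y$ regular. The normalized graph of $Y\dashrightarrow\Nash(X)$ is the normalized blowup of $\Fitt_0(\Omega_{Y/X})$. In particular, $Y$ maps to $\Nash(X)$ if and only if this ideal is invertible, and $\pi$ is an isomorphism over the regular locus of $X$.
\end{corollary}

\begin{proof}
By Lemma \ref{LemMather}(2), $\cN\cO_Y$ and $(\Fitt_0(\Omega_{Y/X})\,\omega_Y)^N$ have the same integral closure.
\end{proof}

\begin{remark}
For $R=\ZZ[x,y]/(xy-p^n)$, we can take Teichm\"uller lifts with $x^\flat y^\flat=(p^\flat)^n$. Then, $\kappa(xy-p^n)=-np^{n-1}$. So $\Nash(X)$ is the normalized blowup of $(x,y,np^{n-1})$, as if $p$ were a variable.
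\end{remark}

\section{An analog of Nobile's Theorem}

We recall that the normal Hilbert coefficient $\overline e_1$ of an excellent normal local ring $(R,\m)$ of dimension $d$ and multiplicity $e$ is defined by
\[
\operatorname{length}\big(R/\overline{\m^{n+1}}\big)=e\binom{n+d}{d}-\overline e_1\binom{n+d-1}{d-1}+\cdots\qquad(n\gg0).
\]

\begin{theorem}[{\cite[Theorem 1.1]{GHM}, \cite[Theorem 1.1]{MQ}}]\label{ThmMQ}
We have $\overline e_1\ge0$. If $\overline e_1=0$, then $R$ is regular.
\end{theorem}

The second reference treats parameter ideals. We apply it to a minimal reduction of $\m$, after making the residue field infinite.

\begin{theorem}\label{ThmNobile}
Let $X$ be an arithmetic variety. Every irreducible component of $\pi^{-1}(\Sing X)$ has codimension one. In particular, $\pi$ is an isomorphism if and only if $X$ is regular.
\end{theorem}

\begin{proof}
Let $X'=\Nash(X)$. Suppose that $\pi^{-1}(\Sing X)$ has codimension at least two near one of its closed points $x$. Let $(R,\m)=\cO_{X',x}$, and let $\eta$ generate $\cN R$. Then, $\eta$ has order zero along every prime divisor of $\Spec R$. Let $Y$ be the normalized blowup of $\m$, and write $\m\cO_Y=\cO_Y(1)=\cO_Y(-E)$ with $E=\sum a_iE_i$. We obtain $NK_Y\sim N\sum k_iE_i$, where $k_i=\hk_{E_i}(X)$. By Lemma \ref{LemMather},
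\[
k_i\ge\hk_{E_i}(X')\ge da_i-1\ge(d-1)a_i.
\]
Let $d_i$ be the degree of $\cO(1)$ on $E_i$, so that $e=\sum a_id_i$.

For a coherent sheaf $F$ on $Y$, let $c(F)$ be the coefficient of $n^{d-2}/(d-2)!$ in $\chi(F\otimes^{L}\cO_E(n))$. The function $c$ is additive, it vanishes on sheaves supported in codimension two, and $c(\cO_{E_i})=-d_i$. Then, $D\mapsto c(\cO_Y(D))-c(\cO_Y)$ is a homomorphism on the class group, and so
\[
c(\omega_Y(E))=c(\cO_Y)-\sum k_id_i-e.
\]
Since $Y$ is Cohen--Macaulay in codimension two, duality on $E$ gives $c(\omega_Y(E))=-c(\cO_Y)$. In addition, $c(\cO_Y)=de/2-\overline e_1$. Therefore,
\[
2\overline e_1=(d-1)e-\sum k_id_i\le0.
\]
By Theorem \ref{ThmMQ}, $R$ is regular. Now $\eta$ generates $\omega_R^{\otimes N}$, so $\Omega_{X'/X}$ vanishes at $x$ by Lemma \ref{LemMather}(2). By Zariski's Main Theorem, $\pi$ is a local isomorphism at $x$. Hence $\pi(x)$ is regular, a contradiction. The last claim follows because $\Sing X$ has codimension at least two.
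\end{proof}

\section{An analog of Hironaka's Theorem}

From now on, $X$ is an arithmetic surface. Its Nash blowup commutes with base change to the Witt vectors of an algebraic closure of a residue field of $\Lambda$. This follows from Lemma \ref{LemMather}(2), applied on a resolution. Thus we assume that $\Lambda=W=W(\KK)$, with $\KK$ algebraically closed of characteristic $p$.

\begin{definition}
An \emph{infinite Nash sequence} is a chain $R_0\subseteq R_1\subseteq\cdots$ in which $(R_n,\m_n)$ is the local ring of a singular point $x_n$ of the $n$-th Nash blowup $X_n$, and $x_{n+1}$ maps to $x_n$.
\end{definition}

Each $X_n$ has finitely many singular points. By K\"onig's Lemma, Theorem \ref{C} says that there is no infinite Nash sequence. We say that a divisor \emph{dominates} $R_n$ if its center is $x_n$. We sometimes replace a local base ring by its completion, and the schemes over it by their base changes. By excellence, this does not affect normality, regularity, the points and divisors over the closed point, or the ideals defined next.

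Let $P$ be a closed point of characteristic $p$ on a regular model, with local ring $S_P$, completion $O$, and parameters $t,z$. For a $W$-subalgebra $A\subseteq S_P$ over which $S_P$ is essentially of finite type, we set $\cJ_P(A)=\Fitt_0(\Omega_{S_P/A})$. We compute it as follows. We write $O=W[[t,z]]/(p-F)$ with $F\in(t,z)$. Let
\[
\cE_P(A)\subseteq O\,dt\oplus O\,dz
\]
be generated by the differentials of all the lifts to $W[[t,z]]$ of the elements of $A$. The quotient by $\cE_P(A)$ is $\Omega_{S_P/A}\otimes O$. Then, the wedge products of elements of $\cE_P(A)$ generate $\cJ_P(A)\,dt\wedge dz$. Point blowups lift to $W[[t,z]]$, and $\cE_P(A)$ commutes with them. We write $df$ for the differential of a lift of $f$. A monomial times a unit is always lifted to the same monomial times a unit.

\begin{theorem}\label{ThmHironaka}
No divisor dominates all the rings of an infinite Nash sequence.
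\end{theorem}

\begin{proof}
Suppose that $E$ dominates every $R_n$. After dropping some terms, $\hk_E(X_n)$ is constant. Let $\eta_n\in\omega_K^{\otimes N_n}$ generate the sheaf $\cN$ of $X_n$ over $R_{n+1}$. By Lemma \ref{LemMather}(1), $\eta_0^{N_n}/\eta_n^{N_0}\in R_{n+1}$. This element has value zero along $E$, so it is a unit. Hence
\begin{equation}\label{EqStable}
\hk_B(X_n)=\hk_B(X_0)\quad\text{for every divisor $B$ with center in }\Spec R_{n+1}.
\end{equation}

We complete $R_0$. Let $Y\to\Spec R_0$ be a resolution with simple normal crossings that contains $E$ and maps to $X_1$. By Theorem \ref{ThmNobile}, some exceptional curve does not dominate $R_1$. So there are exceptional curves $F=\{t=0\}$ and $F'=\{z=0\}$, meeting at a point $Q$, such that $F$ dominates every $R_n$ and $F'$ does not. Consider the divisors that are monomial in $(t,z)$, ordered by their slope $v(z)/v(t)$. For $n\gg0$ there is a first one, $B_n$, that does not dominate $R_n$. It is a curve on $X_n$ through $x_n$. Both facts can be read from the chain joining $F$ to $F'$ on a resolution of $X_n$. Let $\theta_n$ be the slope of $B_n$.

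Since $\m_0\subseteq(tz)$, Lemma \ref{LemMather}(3) and \eqref{EqStable} give, for $v=v_{B_{n+1}}$,
\begin{equation}\label{EqLower}
\hk_{B_{n+1}}(X_n)+1\ge2v(tz).
\end{equation}
In particular, $B_{n+1}\neq B_n$. So $\theta_n$ decreases strictly to a limit $\theta_\infty\ge0$.

Let $h$ be the length of $H^1(Y,\cO_Y(-F))$. We choose $h+1$ disjoint bases of the lattice of Laurent monomials, formed by monomials $t^az^{-b}$ with $a,b>0$ and $0<a-b\theta_\infty\le1$. They are given by successive Farey approximations of $\theta_\infty$ from above. We fix $n$ such that all these monomials have positive value along $B_n$. We order them as $m_1,m_2,\dots$ by the value $v=v_{B_{n+1}}$, and then by the exponent of $z$. Note that $v(m_i)<v(t)$.

Write $\theta_n=a_0/b_0$ in lowest terms, and let $\varphi=z^{b_0}-\lambda t^{a_0}$ with $\lambda\in W$ general modulo $p$. Since $R_0$ is complete, $\varphi$ defines a curve $\Phi\subseteq Y$ that meets the exceptional fiber only at $Q$. For $j\gg0$, the function $g_i=m_i(z^{b_0}/\varphi)^j$ defines a section of $\cO_Y(j\Phi-F)/\cO_Y(-F)$, and hence a class in $H^1(Y,\cO_Y(-F))$. For all but at most $h$ indices $i$, this class is an $R_0$-combination of the later ones. For these $i$ we obtain a global section of $\cO_Y(j\Phi-F)$ of the form
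\[
f_i=g_i+\sum_{i'>i}c_{i'}g_{i'}+tg,\qquad c_{i'}\in R_0,\quad g\in S_Q.
\]
On the monomial blowup of $Y$ that extracts $B_n$, the only pole of $f_i$ is the strict transform of $\Phi$. This curve meets $B_n$ at a general point. Then, $f_i$ has no pole on $X_n$ through $x_n$, and so $f_i\in R_n$.

The $v$-initial form of $f_i$ is a Laurent polynomial with lowest term $m_i$. One of our bases $\{m_i,m_{i'}\}$ avoids the exceptions. The logarithmic Jacobian of the two initial forms has lowest term $\pm m_im_{i'}$, so it is not zero. Computing $df_i\wedge df_{i'}$ at a general point of $B_{n+1}$, we get
$\hk_{B_{n+1}}(X_n)+1\le v(m_im_{i'})<2v(t)$. This contradicts \eqref{EqLower}.
\end{proof}

\begin{corollary}\label{CorVal}
The union of an infinite Nash sequence is a valuation ring.
\end{corollary}

\begin{proof}
The union $V$ is normal and local. If $f,f^{-1}\notin V$, then $V[f]/\m_VV[f]$ is a polynomial ring. So $f$ is residually transcendental for some valuation dominating $V$. Such a valuation is divisorial \cite{Abh}, which contradicts Theorem \ref{ThmHironaka}.
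\end{proof}

\section{Jacobian ideals of sandwiched singularities}\label{SecSand}

In this section, $S$ is a complete regular local $W$-algebra of dimension two, with residue field $\KK$ and fraction field $K$. We fix a regular curve in $\Spec S$ on which $p$ vanishes. A point equal or infinitely near to the origin is \emph{free} if it lies on only one component of the total transform of this curve. Otherwise it is \emph{satellite}. The exceptional divisor $E_P$ of a point $P$ is called free or satellite if $P$ is.

Let $\cH$ be a finite set of divisors centered at the origin. For $h\in\cH$, let $I_h$ be its simple complete ideal, and let $\varphi_h\in I_h$ be general. The curve $\varphi_h=0$ is a branch that meets $h$ transversally at a general point. We set
\[
A=S[\,I_h/\varphi_h\;:\;h\in\cH\,].
\]
By Zariski's theory of complete ideals \cite[Appendix 5]{ZS}, \cite{Lip69}, $A$ is normal. Thus
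\begin{equation}\label{EqA}
A=\{f\in S[\varphi_h^{-1}:h\in\cH]\;|\;v_h(f)\ge0\text{ for all }h\in\cH\}.
\end{equation}
The local ring of a closed point on a normal blowup of $\Spec S$ is a localization of such a ring, where $\cH$ is the set of exceptional curves through the point.

At a free point $P$ on a component $\{t=0\}$, we view $\cE_P(A)$ inside $\Omega=O\dlog t\oplus O\,dz$. A form in $\Omega\setminus\m\Omega$ is \emph{admissible} if its coefficient of $\dlog t$ is a unit or is divisible by $t$. An ideal $t^i\fa$ is \emph{tame} if $t\in\fa$. It is \emph{mild} if it is tame, or if $\fa$ contains an element $z'$ with $\m=(t,z')$. A sum of mild ideals is mild.

\begin{proposition}\label{PropKey}
Let $P$ be a free point on a satellite divisor $D=\{t=0\}$, and suppose that $A\subseteq S_P$.
\begin{enumerate}
\item If no $\varphi_h$ passes through a free point of $D$, then $\cJ_P(A)$ is tame.
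\item In general, $\cE_P(A)=O\,t^a\alpha\oplus\fb\beta$, where $\alpha,\beta$ is a basis of $\Omega$ formed by admissible forms and $\fb$ is mild.
\end{enumerate}
\end{proposition}

Only (1) is used later; we need (2) for the induction. The rest of this section is devoted to the proof.

\subsection{Generators}

Let $P_0$ be the last point before $P$ that is either the origin or a free point on a satellite divisor. Let $S_0=S_{P_0}$, and let $\{u=0\}$ be the component through $P_0$. Then, $u$ divides $p$. There is a second parameter $s$ such that $D$ is monomial in $(u,s)$, with slope $\theta=v_D(s)/v_D(u)\notin\ZZ$. We write $v=v_D$.

A \emph{monomial} is an element $m=u^is^l$ with $(i,l)\in\ZZ^2$, and we set $l(m)=l$. For $\vartheta=a/b$ in lowest terms, $D_\vartheta$ is the monomial divisor of slope $\vartheta$, and $r_\vartheta=s^b/u^a$. For an interval $U\subseteq(0,\infty)$, let $C(U)$ be the monoid of monomials that are nonnegative on all slopes in $U$. Let $B(U)$ be the completion of $S_0[C(U)]$ at its monomial maximal ideal. It is a quotient of $W[[C(U)]]$, and we lift its units to this ring. If $\theta\in U$, then $B(U)$ maps to $O$.

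We choose $s$ so that $\{s=0\}$ meets $D_{\lceil\theta\rceil}$ at a general point. Suppose that $\varphi_h$ passes through $P_0$. Then it passes through a point $Q=\{1-\lambda r_\vartheta=0\}$ of some $D_\vartheta$, with $\lambda$ a unit and $\vartheta\le\lceil\theta\rceil$. We say that $Q$ is a \emph{pole} and that $h$ \emph{belongs} to $Q$. We write $\theta_Q$, $D_Q$, $b_Q$ and $\wt_Q$ for this slope, its divisor, its denominator and its valuation. Since $A\subseteq S_P$, the point where $\varphi_h$ meets $h$ does not precede $P$. Hence $h$ equals $D_Q$ or lies over $Q$. In particular, $v_h$ is proportional to $\wt_Q$ on functions with no branch through $Q$. For the same reason, the $h$ such that $\varphi_h$ misses $P_0$ define a subring $A_0\subseteq A\cap S_0$.

A \emph{$Q$-function} is an element $G\in K$ that is a unit of $B((\theta_Q,\infty))$, and all of whose branches at $P_0$, other than $u$ and $s$, pass through $Q$. By looking at Newton polygons, every function with such branches is a monomial times a $Q$-function. The restriction of $G$ to $D_Q$ is $c(1-\lambda r_{\theta_Q})^{-n}$ for some $n=n(G)$, and $r_{\theta_Q}^nG$ is a unit of $B((0,\theta_Q))$.

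The \emph{flag value} of $f\in K^\times$ is the pair $(c,l)$, where $c$ is the order of $f$ along $\{u=0\}$ and $l$ is the order at $P_0$ of $(f/u^c)|_{u=0}$.

\begin{lemma}\label{LemGlobal}
Suppose that $f$ has flag value $(c,l)$ with $c\ge0>l$. There is a unit $\varepsilon\in S_0$ such that every pole of $\varepsilon f$ in $\Spec S$ is a branch through $P_0$.
\end{lemma}

\begin{proof}
This is clear if $P_0$ is the origin. Otherwise, we apply the notation above to $P_0$ in place of $P$. This gives an earlier point $P_{-1}$, and a slope with denominator $b$. Up to a unit of $S_0$, we have $f=\nu G$. Here $G$ is a $P_0$-function with $n(G)=-l>0$, and $\nu$ is a monomial at $P_{-1}$ of weight $c$ with $0\le l(\nu)<b$. The flag value $(c',l')$ of $\nu G$ at $P_{-1}$ has $l'=l(\nu)+lb<0$. Since $c\ge0$, it has $c'>0$. We conclude by induction.
\end{proof}

This lemma and \eqref{EqA} give the following \emph{membership test}, which we use repeatedly. Let $f$ have flag value $c\ge0>l$. Suppose that its poles at $P_0$ are among the $\varphi_h$ with $h\in\cH'\subseteq\cH$, and that $v_h(f)\ge0$ for $h\in\cH'$. Then, $f\in A$ up to a unit of $S_0$.

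\begin{lemma}\label{LemGen}
The module $\cE_P(A)$ is generated by $\cE_{P_0}(A_0)$ and by the differentials of certain \emph{special} elements $x\in A$, each attached to a pole $Q$. They have the form
\[
x=\varepsilon\nu G,\qquad \varepsilon\in S_0^\times,\qquad 0\le l(\nu)<n(G)b_Q,
\]
where $\nu$ is a monomial and $G$ is a $Q$-function. The special elements of a given pole have distinct flag values.

Let $\delta_Q\ge0$ be the least weight of a special element of $Q$. There is a $Q$-function $G_Q$ with $n(G_Q)=1$ such that $v_h(\nu G_Q)\ge0$ whenever $h$ belongs to $Q$ and $\wt_Q(\nu)\ge\delta_Q$. Its poles, apart from $u$, are among these $\varphi_h$.
\end{lemma}

\begin{proof}
Let $I$ and $\varphi$ be the products of the $I_h$ and of the $\varphi_h$, for $h$ belonging to $Q$. Let $\widetilde\varphi\in S_0$ define the strict transform of $\varphi$. Then, $M=I/\varphi$ is contained in
\[
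M_0=\{f\in\widetilde\varphi^{-1}S_0\;|\;v_h(f)\ge0\text{ for all $h$ belonging to }Q\}.
\]
Let $f\in M_0$ have flag value $(c,l)$ with $l<0$. We write $f=f_1f_2$, where $f_1\in S_0$ has no branch through $Q$ and all the branches of $f_2$ pass through $Q$. We replace $f_1$ by the monomial with the same flag value. This does not lower its weight, so the result is in $M_0$. By Lemma \ref{LemGlobal}, a unit multiple of it is in $M$. It has the stated form, and we choose one such element for each $(c,l)$.

The flag value of any element of $M_0$ can be raised by subtracting a $W$-multiple of a special element, or an element of $S_0$. In the second case we can raise $c$. Since $M$ is a finite module over the complete ring $S$, every element of $M$ is a convergent $W$-combination of special elements plus an element of $M\cap S_0=S$. The modules $M$ generate $A$ over $A_0$, and this proves the first part. For the second, we take a special element of weight $\delta_Q$ and set $G_Q=(1-\lambda r_{\theta_Q})^{n(G)-1}G$.
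\end{proof}

\subsection{Three estimates}

In this subsection and the next one, we assume that $\theta_Q\ne\theta$ for every pole. We say that $Q$ is a \emph{left} pole if $\theta_Q<\theta$, and a \emph{right} pole otherwise. We define an interval, a monomial and a set of monomials by
\[
\begin{array}{llll}
\text{left:}&U_Q=(\theta_Q,\infty),&r_Q=r_{\theta_Q},&\Sigma_Q=\{\wt_Q\ge\delta_Q,\ 0\le l<b_Q\};\\[2pt]
\text{right:}&U_Q=(0,\theta_Q),&r_Q=r_{\theta_Q}^{-1},&\Sigma_Q=\{\wt_Q\ge\delta_Q,\ -b_Q\le l<0\}.
\end{array}
\]
Let $\Gamma$ be the set of monomials $\mu$ such that $A$ contains $\mu$ times a unit of $B(U)$, for some $U\ni\theta$. We call $\mu$ the \emph{leading monomial} of this element. Every special element of $Q$ has a leading monomial, with $U=U_Q$. By the membership test, each $\mu\in\Sigma_Q$ is the leading monomial of an element $x_\mu=\varepsilon\nu G_Q\in A$. We choose $y_Q\in\Sigma_Q$ of least value and, among these, with $|l|$ least. Every special element of $Q$ has value at least $v(y_Q)$, because its leading monomial lies in $r_Q^i\Sigma_Q$ for some $i\ge0$.

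Let $\cE=\cE_P(A)$, and let $\tau$ be the least integer such that $t^\tau\Omega\subseteq\cE$. The forms $\dlog u$ and $\dlog s$ are a basis of $\Omega$. Consider a form
\[
t^i\varepsilon\,(\ell+\gamma),\qquad\varepsilon\in O^\times,\quad\gamma\in t\Omega,
\]
where $\ell$ has constant coefficients and is nonzero modulo $p$. We say that it has \emph{order} $i$ and \emph{direction} $\ell$. It is \emph{good on} $U$ if the coefficients of $\gamma$ lie in the maximal ideal of $B(U)$. The forms of this kind in $\cE$ of order less than $\tau$ have proportional directions modulo $p$. Hence there is a proper subgroup $\Pi$ of the lattice of monomials that contains
\begin{itemize}
\item all $p$-th powers;
\item every $\mu\in\Gamma$ with $v(\mu)<\tau$;
\item every $\mu$ such that $\dlog\mu$ is the direction of a form in $\cE$ of order less than $\tau$.
\end{itemize}

We recall some facts on the minimal generators of $C(U)$. Consecutive ones form a basis of the lattice. All of them lie in the triangle spanned by $1$ and the two extreme ones. Three consecutive ones satisfy $m_{i-1}m_{i+1}=m_i^k$ with $k\ge2$, so their values form a convex sequence.

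\begin{lemma}\label{LemOwn}
Let $Q$ be a pole, $r=r_Q$, and let $U\ni\theta$ be an interval with endpoint $\theta_Q$. Let $\mu\in\Sigma_Q$, and let $w$ be a monomial with $\wt_Q(w)=1$ and $v(w)>0$. Suppose that $x_\mu w'\in A$, where $w'/w$ is a unit of $B(U)$ that is constant on $D_Q$. Suppose also that every monomial of $C(U)$ of value at most $v(r)$ is $r$ or a power of $w$. Then the coefficient of $\dlog x_\mu\wedge\dlog w'$ divides $r$ in $O$. In particular, $\tau\le v(\mu wr)$.
\end{lemma}

\begin{proof}
We write $\mu=w^ir^j$. The unit $x_\mu/\mu$ restricts to $c_0/(1-c_1r)$ on $D_Q$, with $c_1\neq0$. Modulo terms of value greater than $v(r)$, we obtain
\[
\dlog w'\equiv f_1\dlog w,\qquad\dlog x_\mu\equiv f_2\dlog w+(j+c_1r)\dlog r,
\]
where $f_1$ is a unit. We are done if $j=0$ or $p\nmid j$. Otherwise, $u$ divides $j$ in $O$, and it suffices to show that $v(u)>v(r)$. If this fails, then $u$ is a power of $w$. So $w=u$, $b_Q=1$ and $|j|\le1$, a contradiction. The last claim holds because $\cE$ contains $dx_\mu$ and $x_\mu\,dw'$.
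\end{proof}

Let $U$ be as in Lemma \ref{LemOwn}, let $y=y_Q$, and let $g\neq r$ be a minimal generator of $C(U)$. We say that $g$ is \emph{available} if $A$ contains $x_yg$ times a unit of $B(U)$ that is constant on $D_Q$. This holds if $yg\in\Sigma_Q$. We say that $g$ \emph{overflows} if $yg/r\in\Sigma_Q$. In this case $|l(yg/r)|<|l(y)|$, and so $v(g)>v(r)$ by the choice of $y$. If $l(g)$ is zero or has the sign of $l(r)$, then $yg\in\Sigma_Q$ or $g$ overflows.

Now let $U\ni\theta$ be any interval such that $C(U)$ contains two monomials of the same value $\rho$. We denote by $H$ the set of its minimal generators of value at most $\rho$. They are consecutive, and there are at least two. Furthermore,
\begin{equation}\label{EqTie}
H=\{n_1,n_2\}\quad\Longrightarrow\quad v(n_1n_2)\le\rho+1.
\end{equation}
Indeed, $v(n_1)$ and $v(n_2)$ are coprime, and so $\rho\ge v(n_1)v(n_2)$.

\begin{lemma}\label{LemCore}
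Suppose that $\theta_Q$ is an endpoint of $U$, and that each element of $H\setminus\{r_Q\}$ is available or overflows. Then, $\tau\le v(y_Q)+\rho+1$.
\end{lemma}

\begin{proof}
Suppose otherwise, and set $y=y_Q$ and $r=r_Q$. Then, $\Pi$ contains $y$ and every available element of $H$. So no two consecutive elements of $H$ are available. If $r\notin H$, nothing in $H$ overflows, which is impossible. Hence $H$ contains $r$ and its neighbor $m$, which has weight one.

If $m$ overflows, we apply Lemma \ref{LemOwn} with $w=m/r$, and we get $\tau\le v(ym)$. So $m$ is available and does not overflow. If $H=\{r,m\}$, we apply Lemma \ref{LemOwn} with $w=m$, together with \eqref{EqTie}. Otherwise, the next generator $m_2$ is in $H$, and it overflows. Then, $l(m)$ has the sign of $l(r)$, and so $y$, $ym$ and $ym_2/r$ are non-collinear points of $\Sigma_Q$. Their triangle contains a unimodular triangle. Its vertices lie in $\Sigma_Q$ and have value less than $\tau$. This is impossible because $\Pi$ is proper.
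\end{proof}

\begin{lemma}\label{LemPower}
Let $x$ be a special element of $Q$ or one of the $x_\mu$, and suppose that its leading monomial $\mu$ is a $p$-th power. Let $n_1,n_2$ be consecutive minimal generators of $C(U_Q)$ with the two least values $v(n_1)\le v(n_2)$. Then, $\tau\le v(\mu n_2)$. Moreover, modulo $t^\tau\Omega$, the form $dx$ is zero or is good on $U_Q$ of order at least $v(\mu)$.
\end{lemma}

\begin{proof}
Suppose that $\tau>v(\mu n_2)$. We choose both $n_i$ different from $r=r_Q$ if this is possible. If $n_i\ne r$ and $v(n_i)\le v(r)$, then $n_i\in\Pi$. Indeed, $y_Qn_i\in\Sigma_Q$ unless $Q$ is a right pole and $n_i=s$. In that case $l(\mu)\le-2$, and the membership test applied to $sx$ gives $\mu s\in\Gamma$. It follows that $\{n_1,n_2\}=\{r,m\}$, where $m$ is the neighbor of $r$.

We have $\mu m/r^i\in\Sigma_Q$ for some $i\ge0$. Then, $m/r^i\in\Pi$, and so $r\notin\Pi$. If $\mu\notin\Sigma_Q$, the membership test applied to $x/r$ gives $r\in\Pi$. Thus $\mu\in\Sigma_Q$. If $v(r)<v(m)$, then $v(p)\geq v(u)>v(r)$, and $dx_\mu$ has order $v(\mu r)$ and direction $\dlog r$. This again gives $r\in\Pi$. Thus $v(m)\le v(r)$, so $m\in\Pi$ and $i=0$. Now Lemma \ref{LemOwn} applies with $w=m$. Since $\dlog x_\mu\in m\Omega$, we can subtract a multiple of $x_\mu\,dw'$ from $dx_\mu$ to remove its component along $\dlog w'$. We obtain $\tau\le v(\mu r)$, a contradiction.

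For the last claim, the coefficients of $\dlog x$ lie in the maximal ideal of $B(U_Q)$. We expand them in monomials with Teichm\"uller coefficients, and discard the terms of value at least $v(n_2)$. Only powers of $n_1$ remain.
\end{proof}

\subsection{Proof of Proposition \ref{PropKey}(1)}

By induction on the number of points preceding $P$, part (2) holds for $\cE_{P_0}(A_0)$. It also holds if $P_0$ is the origin, where this module is generated by $u\dlog u$ and $ds$. Since $\theta\notin\ZZ$, a mild ideal at $P_0$ extends to a power of $(t)$ in $O$. So the image of $\cE_{P_0}(A_0)$ has two generators, each a power of $t$ times an admissible form at $P_0$. We call them \emph{incoming}.

Up to a unit, an admissible form at $P_0$ is $\dlog u+f\,ds$, or $ds+(\varepsilon u^k+usf)\dlog u$ with $\varepsilon$ a unit and $1\le k\le\infty$. Hence each incoming generator is of one of the following types, where $k$ is an integer or $\infty$:
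\begin{itemize}
\item it has direction $\dlog u$ and is good on $(k,\infty)$, with $0\le k<\theta$;
\item it has direction $\dlog s$ and is good on $(0,k)$, with $\theta<k\le\infty$.
\end{itemize}
By Lemmas \ref{LemGen} and \ref{LemPower}, $\cE$ is generated by $t^\tau\Omega$, by the incoming forms, and by forms coming from special elements. A form coming from a pole $Q$ is good on $U_Q$ and has order at least $v(y_Q)$.

We choose two generators $\gamma,\gamma'$ whose wedge product has the least value $J$. We must show that $t^{J+1}\bigwedge^2\Omega\subseteq\bigwedge^2\cE$. If one of them is in $t^\tau\Omega$, we can choose that one so that the product is $t^J$ times a generator of $\bigwedge^2\Omega$. The product also has this form if both are incoming. In the remaining cases, let $i\le i'$ be their orders, and let $U$ be the intersection of their intervals. Up to a unit, the coefficient of $\gamma\wedge\gamma'$ is $t^{i+i'}f$ with $f\in B(U)$. Let $\rho=v(f)$. We are done if the initial form of $f$ is a monomial. So we assume that $C(U)$ has two monomials of value $\rho$, and $H$ is defined. It suffices to show that $\tau\le i'+\rho+1$, because we can then wedge $t^\tau\Omega$ with the generator of order $i$. Suppose, for a contradiction, that
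\[
\tau>i'+\rho+1.
\]

\emph{Case 1: the forms come from a left pole and a right pole.} We name the poles $Q$ and $Q'$ so that $v(y_Q)\ge v(y_{Q'})$. The exponent $l$ is nonnegative on the left strip and negative on the right strip. So the value of $y_Q/y_{Q'}$ increases as the slope moves from $\theta$ towards $\theta_{Q'}$. Then, $\wt_{Q'}(y_Q)\ge\delta_{Q'}$. Let $G'=x_{y_{Q'}}/y_{Q'}$, which is a unit of $B(U_{Q'})$. Let $g\in H\setminus\{r_Q\}$ be an element that does not overflow. Then, $l(y_Qg)$ lies in the range of one of the two strips, and $y_Qg$ has weight at least $\delta_Q$ at $Q$ and at least $\delta_{Q'}$ at $Q'$. Hence $x_{y_Q}gG'$ passes the membership test, and $g$ is available. This contradicts Lemma \ref{LemCore}.

In the other cases, let $Q$ be the pole involved whose slope is nearest to $\theta$. We set $y=y_Q$ and $r=r_Q$.

\emph{Case 2: $\theta_Q$ is not an endpoint of $U$.} Since $\theta_Q\le\lceil\theta\rceil$, the pole $Q$ is left, and the other form is incoming with $U=(k,\infty)$ and $k\geq1$. The monoid $C(U)$ is generated by $u$ and $e=s/u^k$. Let $w'=x_{yu}/x_y\in uS_0^\times$. The product of $\dlog w'$ with $u^{-k}(ds+(\varepsilon u^k+usf)\dlog u)$ is $e$ times a generator of $\bigwedge^2\Omega$. Since $x_y\,dw'\in\cE$, we get $\tau\le i'+v(ue)$. This contradicts \eqref{EqTie}.

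From now on, the extreme generators of $C(U)$ are $r$ and a monomial $e$ with $|l(e)|\le1$. Every other generator is available or overflows. By Lemma \ref{LemCore}, we have $e\in H$ and $ye\notin\Sigma_Q$. Let $n\in H$ be the neighbor of $e$.

\emph{Case 3: $Q$ is a left pole.} Then, $e=u^k/s$, $l(y)=0$, and the other form is incoming with direction $\dlog s$. So $\Pi$ contains $s$ and $y$, and hence $y$ is a $p$-th power. Since $yu\in\Sigma_Q$ and $u\notin\Pi$, we have $n\ne u$. Thus $l(n)\ge1$. Then, $C(U_Q)$ contains two independent monomials of value at most $\rho+1$. If $H=\{n,e\}$, these are $n$ and $ne$; otherwise they are two elements of $H\setminus\{e\}$. This contradicts Lemma \ref{LemPower}.

\emph{Case 4: $Q$ is a right pole.} Then, $l(y)=-1$. Since $y\in\Pi$, we have $u\notin\Pi$. So the other form is not incoming with direction $\dlog u$, and hence $e=s$. As before, $n\ne u$, and so $l(n)\le-1$. For $g\in H\setminus\{r,s\}$ we have $yg\in\Sigma_Q$, and so $g\in\Pi$. If $H=\{n,s\}$, then $yns\in\Sigma_Q$, and so $ns\in\Pi$ by \eqref{EqTie}. Since $\Pi$ is proper, these two facts imply that
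\[
s\notin\Pi,\qquad r\in H,\qquad r\notin\Pi.
\]
In particular, neither form is incoming. They come from special elements $x$ of $Q$ and $x'$ of a right pole $Q'$. Their leading monomials $\mu$ and $\mu'$ lie in $\Pi$. If $l(\mu)\le-2$, then $sx$ passes the membership test, and $s\in\Pi$. The same applies to $\mu'$. Thus $l(\mu)=l(\mu')=-1$. Since $\mu u,\mu'u\in\Gamma$ and $u\notin\Pi$, we get $\mu=\mu'$. This monomial is the flag value of both $x$ and $x'$, so $Q\ne Q'$. Now $G_Q$ is a unit at $Q'$, and $x'$ has weight at least $\delta_Q$ along $D_Q$ and no branch through $Q$. Hence $x'G_Q$ passes the membership test. Its leading monomial is $\mu r$, and so $r\in\Pi$. This is a contradiction. \qed

\subsection{Proof of Proposition \ref{PropKey}(2)}

Let $A_1\subseteq A$ be obtained by omitting the $h$ that belong to poles on $D$. By the previous subsection, $\cE_P(A_1)=O\,t^a\alpha\oplus\fb_1\beta\subseteq t^a\Omega$. Here $\alpha$ is congruent to a constant form modulo $t$, so it is admissible; $\beta$ is $\dlog t$ or $dz$; and $\fb_1$ is tame. We are done if $D$ contains no pole.

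Otherwise, let $Q\in D$ be a pole for which $\delta=\delta_Q$ is least. Let $r=r_\theta$, and write $Q=\{1-\lambda r=0\}$. The special elements of the poles on $D$ have differentials in $t^\delta\Omega$. For $c\ge\delta$, the ring $A$ contains an element $f_c=\varepsilon\nu G_Q$ of value $c$, with initial form a constant times $\nu/(1-\lambda r)$. We note that a nonzero function
\begin{equation}\label{EqSimple}
c_0+c_1\frac{\lambda r}{1-\lambda r},\qquad c_0,c_1\in\KK,
\end{equation}
has at most a simple zero at $P$.

Suppose that $a\le\delta$. Then, $\cE_P(A)=O\,t^a\alpha\oplus(\fb_1+\fb_2)\beta$, where $\fb_2\subseteq(t^\delta)$ comes from the new elements. The restriction of $\alpha\wedge\dlog f_\delta$ to $D$ has the form \eqref{EqSimple}. If it is zero, then $\alpha$ has direction $\dlog r$ and $p$ divides $\delta$, and so $\alpha\wedge\dlog f_{\delta+1}$ does not vanish at $P$. In both cases $\fb_2$ is mild.

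Suppose that $a>\delta$ and $p\mid\delta$. The coefficient of $\dlog t$ in every element of $\cE_P(A)$ is divisible by $t^{\delta+1}$. Then, $\cE_P(A)=O\,t^{\delta+1}\dlog f_{\delta+1}\oplus\fb\,dz$ with $\fb\subseteq(t^\delta)$. The restriction of $\dlog f_\delta$ to $D$ is $\dlog r$ times a nonzero function \eqref{EqSimple}. So $\fb$ is mild.

Suppose that $a>\delta$ and $p\nmid\delta$. Then, $\cE_P(A)=O\,t^\delta\dlog f_\delta\oplus\fb\,dz$ with $\fb\subseteq(t^\delta)$. The product $\dlog f_\delta\wedge\dlog f_{\delta+1}$ restricts to a nonzero function \eqref{EqSimple}. So $\fb$ is mild if $\fb\subseteq(t^{\delta+1})$. Otherwise, the initial form of some special element $\varepsilon\nu G$ of value $\delta$ is not proportional to that of $f_\delta$. Either it is attached to another pole $Q'\in D$, or it is attached to $Q$ and $n(G)\ge2$. We set $w=G_{Q'}$ in the first case, and $w=(1-\lambda r)^{n(G)-2}G/G_Q$ in the second. Then, $f_\delta w$ passes the membership test, and $w|_D$ has degree one. Hence $\fb=(t^\delta)$. \qed

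\section{Resolution of arithmetic surfaces}

We recall some facts on a rational surface singularity $(R,\m)$ \cite[Sections 1, 11, 12]{Lip69}. The singularities of any normal surface birational over $\Spec R$ are rational. On a resolution, the exceptional curves are smooth and rational, they cross normally, and $\m$ generates the ideal of the fundamental cycle. If $R$ is complete, a line bundle is determined by its degrees on these curves. Then the zeros of a section of a nef line bundle can be prescribed at general points. Hence the global sections of such a bundle surject onto its sections on one exceptional curve, or on the union of two that meet.

We say that $R$ is \emph{minimal} if it is rational and its fundamental cycle is reduced on the minimal resolution. The next two lemmas follow Spivakovsky's analysis of these singularities over $\CC$ \cite{Spi}.

\begin{lemma}\label{LemReduced}
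Let $(R,\m)$ be rational, and let $P$ be a point in the exceptional fiber of a resolution. Suppose that $v_D(\m)=1$ for each exceptional curve $D$ through $P$. If there is one such curve, then $\cJ_P(R)$ is principal. If there are two, then it is principal or a principal ideal times $\m_P$.
\end{lemma}

\begin{proof}
We complete $R$. We choose parameters so that $\m S_P$ is generated by an element $x\in\m$ equal to $t$ in the first case and to $tz$ in the second. Let $L_c=\{g\in S_P\;|\;x^cg\in R\}$. Its restriction to the curves through $P$ is a complete linear system containing $1$. Let $c$ be least such that this system is not constant. Every element of $R$, including $p$, is a polynomial in $x$ with Teichm\"uller coefficients plus an element of $x^cL_c$. Hence $\cJ_P(R)$ is generated by the coefficients of the forms $x^c\,dx\wedge dg$ with $g\in L_c$.

In the first case, some $g$ restricts to a local coordinate, and so $\cJ_P(R)=(x^c)$. In the second case, the coefficient of $dx\wedge dg$ is $z\partial_zg-t\partial_tg\in\m_P$. If the system has positive degree on both curves, these elements generate $\m_P$. If it has degree zero on $\{z=0\}$, say, they generate $(z)$.
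\end{proof}

\begin{lemma}\label{LemMinimal}
No ring in an infinite Nash sequence is minimal.
\end{lemma}

\begin{proof}
Suppose that $R_n$ is minimal, with minimal resolution $Y$. By Lemma \ref{LemReduced} and Corollary \ref{CorUniv}, the blowup of some points of $Y$ maps to $X_{n+1}$, and the new curves are not contracted. So the curves in the minimal resolution of $R_{n+1}$ are among those of $Y$, and $\m_{n+1}$ has value one on them. Then, $R_{n+1}$ is minimal. By induction, we obtain a decreasing chain of nonempty finite sets of divisors. This contradicts Theorem \ref{ThmHironaka}.
\end{proof}

\begin{lemma}\label{LemBlocked}
Let $(R,\m)$ be the local ring of a closed point on a normal blowup of $\Spec S$, with $S$ as in Section \ref{SecSand}. Let $P$ be a free point on a satellite divisor $D$. If $D$ dominates $R$ and $E_P$ does not, then $v_D(\m)=1$.
\end{lemma}

\begin{proof}
Let $t,z$ be parameters at $P$ with $D=\{t=0\}$. Let $h$ be the first monomial divisor at $P$ that does not dominate $R$. Then, $h\in\cH$, and its slope $a/b$ is at most one. Let $\widetilde\varphi_h\in S_P$ define the strict transform of $\varphi_h$. The function $f=tz^{b-1}/\widetilde\varphi_h$ has flag value $(1,-1)$ at $P$, and $v_h(f)=b-a\ge0$. By Lemma \ref{LemGlobal} and \eqref{EqA}, $f\in R$ up to a unit of $S_P$.
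\end{proof}

We are now ready to prove our main result.

\begin{theorem}\label{ThmMain}
Every arithmetic surface becomes regular after finitely many Nash blowups.
\end{theorem}

\begin{proof}
Suppose that $R_0\subseteq R_1\subseteq\cdots$ is an infinite Nash sequence. By Corollary \ref{CorVal}, its union $V$ is a valuation ring, and it is not divisorial. We start at the center of $V$ on a resolution of $R_0$, and we blow up the successive centers. This gives regular local rings whose union is $V$ \cite[Lemma 12]{Abh}. Hence each ring of either chain is dominated by a ring of the other one. We fix one of these regular rings, $S$, and a regular exceptional curve $\{u=0\}$ in it. After dropping some terms, $S\subseteq R_0$. We complete $S$. All the $R_n$ are rational, and Section \ref{SecSand} applies to them.

We use the following consequence of Zariski's Main Theorem. If $P$ is a free point such that $S_P$ dominates $R_n$, then the exceptional curve through $P$ dominates $R_n$. Otherwise $R_n=S_P$ would be regular.

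Suppose first that only finitely many centers of $V$ are satellite. By choosing $S$ later in the chain, we assume that none is. Then $u$ defines the exceptional curve at every center. Let $P$ be a center with $R_0\subseteq S_P$. If $R_n\subseteq S_P$, then $\cJ_P(R_n)$ is principal by Lemma \ref{LemReduced}, and so $R_{n+1}\subseteq S_P$. Hence $E_P$ dominates every $R_n$. This contradicts Theorem \ref{ThmHironaka}.

Thus there is a satellite center $P^*$ with $R_0\subseteq S_{P^*}$. We claim that the following holds for every $n$:
\begin{equation}\label{EqStar}
\text{if $P$ is a free point over $P^*$ and $E_P$ dominates $R_n$, then $R_n\subseteq S_P$.}
\end{equation}
This is clear for $n=0$. Assume it for $n$, and let $P$ be a free point over $P^*$ such that $E_P$ dominates $R_{n+1}$. Let $P_1$ be the first point in the maximal run of consecutive free points that ends at $P$. It lies on a satellite divisor $D=\{t=0\}$. We go backwards along the run, using alternately \eqref{EqStar} and the observation above. We find that $R_n\subseteq S_{P_1}$ and that $D$ dominates $R_n$.

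If $R_n\subseteq S_{P'}$ for every free point $P'\in D$, then no $\varphi_h$ passes through a free point of $D$. So $\cJ_{P_1}(R_n)$ is tame by Proposition \ref{PropKey}(1). Otherwise, $v_D(\m_n)=1$ by \eqref{EqStar} and Lemma \ref{LemBlocked}. So $\cJ_{P_1}(R_n)$ is principal by Lemma \ref{LemReduced}. If this ideal is principal, then $R_{n+1}\subseteq S_{P_1}\subseteq S_P$, as desired.

In the remaining case it equals $t^i(t,z^j)$ with $j\ge1$. The blowup of $(t,z^j)$ maps to $X_{n+1}$, and its exceptional curve is not contracted. Since $v_{E_P}(t)=1$, the center of $E_P$ on this blowup is a closed point outside the strict transform of $D$. No curve through this point is contracted, so its local ring is $R_{n+1}$. This ring is regular or of type $A_{j-1}$. The first is excluded by hypothesis, and the second by Lemma \ref{LemMinimal}. This proves \eqref{EqStar}.

Finally, we take $n$ such that $S_{P^*}\subseteq R_n$. Let $D$ be a curve in the minimal resolution of $R_n$. By \eqref{EqStar}, $D$ is satellite. Suppose that $D$ meets at least three other exceptional curves. All but two points of $D$ are free, so $R_n\not\subseteq S_P$ for some free point $P\in D$. By \eqref{EqStar} and Lemma \ref{LemBlocked}, $D$ has coefficient one in the fundamental cycle $Z$. Then, $Z_{\mathrm{red}}\cdot D\le Z\cdot D\le0$. If $D$ meets at most two other curves, then $Z_{\mathrm{red}}\cdot D\le0$ because $D^2\le-2$. We conclude that $Z=Z_{\mathrm{red}}$. Hence $R_n$ is minimal, which contradicts Lemma \ref{LemMinimal}.
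\end{proof}

\begin{remark}
After Section 2 we never use that $p\neq0$ in $K$. So the proofs of Theorems \ref{ThmNobile} and \ref{ThmMain} also apply to normal varieties over a perfect field of prime characteristic, with $\cN$ the image of $\Omega^d_X$.
\end{remark}

\end{document}
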